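# The number of favourite sites of an arbitrary random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tóth proved that simple random walk on $\mathbb Z$ eventually has at most three favourite sites. We determine the limit superior of the number of favourite sites for every random walk on $\mathbb Z^d$, with no moment, symmetry or regularity assumption. Let $G(n)$ be the expected number of visits to the origin up to time $n$. At least three favourites always occur infinitely often. For $r\ge4$, at least $r$ favourites occur infinitely often if and only if $\sum_n n^{-1}G(n)^{2-r}=\infty$. Every value $3,4,\dots,\infty$ of the limit superior is attained by a recurrent walk on $\mathbb Z$. The value is $3$ on every periodic planar lattice, which answers a question of Hao, Li, Okada and Zheng.

## 1. Introduction

Let $X_n=\xi_1+\dots+\xi_n$ be a random walk on $\mathbb Z^d$ with i.i.d. steps of law $\mu\neq\delta_0$. Put
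$$L_n(x)=\#\{0\le k\le n:X_k=x\},\qquad \mathcal K_n=\{x:L_n(x)=\max_yL_n(y)\},\qquad G(n)=\sum_{k=0}^nP(X_k=0).$$
The elements of $\mathcal K_n$ are the *favourite sites*. Let $f(r)$ be the number of times $n$ at which $X_n\in\mathcal K_n$ and $\#\mathcal K_n=r$. It does not matter whether time $0$ is counted, since $(X_{n+1}-X_1)_{n\ge0}$ has the law of $X$.

### Previous results

Erdős and Révész [2] asked, for simple random walk, whether $\#\mathcal K_n=r$ occurs infinitely often (i.o.) for $r\ge3$.

* On $\mathbb Z$, Tóth [7] proved that $Ef(4)<\infty$. Ding and Shen [1] proved that three favourites occur i.o. Thus $\limsup\#\mathcal K_n=3$.
* On $\mathbb Z^2$, Hao, Li, Okada and Zheng [5] proved that $\limsup\#\mathcal K_n=3$.
* For $d\ge3$ the limit superior is infinite [3], and the sharp growth rate is found in [5]. Zhou, Hu and Song [9] proved the analogous results for asymmetric simple random walk on $\mathbb Z$.
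* Ghosh, Noren and Roitershtein [4] extended Tóth's bound to persistent random walk.

All of these results concern nearest-neighbour walks. The upper bound in [7] uses the Ray–Knight theorem, and the one in [5] uses the specific structure of $\mathbb Z^2$. The authors of [5] expect the same answer on all periodic planar lattices. They ask for an argument that covers these lattices and more general walks.

### New results

**Theorem 1.** *Let $X$ be any random walk on $\mathbb Z^d$ with $\mu\ne\delta_0$.*

*(a) Almost surely $\#\mathcal K_n\ge3$ i.o.*

*(b) Let $r\ge4$ and*
$$S_r=\sum_{n\ge1}\frac1{n\,G(n)^{r-2}}.$$
*If $S_r<\infty$, then $Ef(r)<\infty$, and almost surely $\#\mathcal K_n<r$ for all large $n$. If $S_r=\infty$, then almost surely $\#\mathcal K_n\ge r$ i.o.*

For a Markov chain, write $G_x(n)=\sum_{k\le n}P_x(X_k=x)$ and $G(n)=\inf_xG_x(n)$.

**Theorem 2.** *Part (b) also holds for simple random walk on any infinite connected graph of bounded degree with $\sup_{x,n}G_x(n)/G(n)<\infty$. For such a walk, $S_3=\infty$ implies that almost surely $\#\mathcal K_n\ge3$ i.o.*

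**Corollary 3.** *Almost surely $\limsup\#\mathcal K_n=3$ in each of the following cases:*

1. *$X$ is a walk on $\mathbb Z$ with mean zero and $E\big[|\xi_1|\sqrt{\log(2+|\xi_1|)}\big]<\infty$.*
2. *$X$ is a walk on $\mathbb Z^2$ with mean zero and finite variance.*
3. *$X$ is simple random walk on a connected locally finite graph on which $\mathbb Z^2$ acts freely by automorphisms with finitely many orbits.*

*In contrast, let $0\le\tau\le1$, and let $\mu(x)$ be proportional to $x^{-2}\log^{1-\tau}(2+|x|)$ on $\mathbb Z\setminus\{0\}$. This walk is recurrent, and almost surely*
$$\limsup_n\#\mathcal K_n=2+\lfloor1/\tau\rfloor,$$
*where the right side is $\infty$ for $\tau=0$.*

### Method and credits

The upper bound (Section 3) breaks a tie by inserting short cycles at the tied sites. These sites stay among the most visited ones, so they can be recovered from the new path. A chaining argument over excursion lengths bounds the cost of the insertions. The divergent case (Section 4) follows from a last-exit inequality. Part (a) is proved in Section 5 by a weighted second moment argument, after a conditioning that makes disjoint pairs of sites independent.

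Several ideas come from earlier work. From [5] I take the treatment of short excursions as holding times whose number must be shown to be typical, the pairing of sites into dominoes, and the strategy of producing ties by avoiding the current favourites. The second moment method was applied to triple ties in [1]. Lemma 2.1 is a form of the multi-valued map principle familiar from self-avoiding walks. A related loop decomposition is used for a different problem in [6].

## 2. Preliminaries

Constants $c,C>0$ may depend on the chain and on $r$, and may change from line to line. The natural filtration is $(\mathcal F_n)$.

The *weight* $w(\gamma)$ of a finite path $\gamma$ is the product of its transition probabilities. Only paths of positive weight are considered. The weight of a set of paths is the sum of their weights. An *excursion at $y$* is a path of positive length from $y$ to $y$ with no other visit to $y$. It is a *cycle* if no other site is repeated.

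In Sections 2–4, $X$ is a Markov chain on a countable set with a fixed starting point, satisfying two hypotheses.

**(H1)** $G_x(n)\le C_0G(n)$ for all $x$ and $n$.

**(H2)** There are $k_0$ and $p_0>0$ such that every finite set can be ordered as $x_1,\dots,x_r$ with the following property. For each $i$ there is a cycle $\omega_i$ at $x_i$, of length at most $k_0$ and weight at least $p_0$, that avoids $x_1,\dots,x_{i-1}$.

Both hypotheses hold for a random walk on $\mathbb Z^d$ that can return to the origin. For (H2), root a fixed cycle at its lexicographically smallest point, use its translates, and order the set lexicographically.

They also hold in the setting of Theorem 2. Order the set by decreasing distance to its complement, and let $\omega_i$ go from $x_i$ to a neighbour closer to the complement and back.

### Levels and scales

Let $T_{h,k}$ be the first time at which $k$ distinct sites have each been visited at least $h$ times. Put $T_h=T_{h,1}$ and
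$$E_{h,r}=\{T_{h,r}<T_{h+1}\}.$$

The last-exit decomposition gives
$$P_x(\text{no return to $x$ by time }m)\le1/G(m).\tag{2.1}$$
So in any block of $hm$ steps, with conditional probability at least $(1-1/G(m))^h$, the chain returns $h$ times to its position at the start of the block. Since $G(k_0)\ge1+p_0$, it follows that
$$\sup_xE_xT_{h+1}\le hm\,e^{Ch/G(m)}\qquad(m\ge k_0).\tag{2.2}$$
In particular every $T_h$ is finite. Hence $f(r)=\sum_h1_{E_{h,r}}$, and $\#\mathcal K_n\ge r$ i.o. exactly when $E_{h,r}$ occurs for infinitely many $h$.

For $i\ge0$ put
$$m_i=2^{2^i},\qquad g_i=G(m_i),\qquad h_i=2^ig_i.$$
Then $h_{i+1}\ge2h_i$ and $h_i\le m_i^2$. By (2.2) there is a constant $\alpha\ge4$ such that
$$\sup_xE_xT_{h+1}\le m_i^\alpha\qquad\text{if }h\le h_i\text{ and }m_i\ge k_0.\tag{2.3}$$
Since $G$ is nondecreasing, for $r\ge3$ we have
$$S_r<\infty\iff\sum_i2^ig_i^{2-r}<\infty.\tag{2.4}$$

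### Rank, insertion and deletion

Consider finite paths $\gamma$ from the starting point, and let $L_\gamma$ denote their local times. The *level* $\ell(\gamma)$ is the local time of $\gamma$ at its endpoint. The *rank* of $\gamma$ is $\#\{y:L_\gamma(y)\ge\ell(\gamma)\}$.

The path $(X_0,\dots,X_n)$ has level $h$ and rank $k$ exactly when $n=T_{h,k}$. Summing over $n$ gives
$$w\{\gamma:\ \ell(\gamma)=h,\ \operatorname{rank}(\gamma)\le k\}\le k.\tag{2.5}$$

Fix a site $y$ and a set $\mathcal C$ of excursions at $y$, of total weight $p>0$. A path $\gamma$ contains $s(\gamma)=(L_\gamma(y)-1)_+$ excursions at $y$. Let $N(\gamma)$ be the number of these that lie in $\mathcal C$. When $s(\gamma)\ge1$, put
$$\rho(\gamma)=\frac{N(\gamma)}{p\,s(\gamma)}.$$
An *insertion* splices an element of $\mathcal C$ into $\gamma$ at a visit to $y$. A *deletion* removes one of the $N(\gamma)$ excursions. Neither operation changes the endpoint.

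**Lemma 2.1.** *Let $\mathcal S,\mathcal S'$ be sets of paths and let $b>0$. Prescribe a pair $(y,\mathcal C)$ for each of $j$ successive operations. The pairs may depend on the endpoint of the path. Suppose that, starting from $\mathcal S$, the operations are always possible and always lead to $\mathcal S'$.*

*(i) If the operations are insertions, and $\rho\le b$ just after each one, then $w(\mathcal S)\le b^jw(\mathcal S')$.*

*(ii) If they are deletions, and $\rho\ge b$ just before each one, then $w(\mathcal S)\le b^{-j}w(\mathcal S')$.*

*Proof.* We may fix the endpoint. Let $\mathsf I$ be the Markov kernel that chooses a visit to $y$ uniformly and inserts $\omega\in\mathcal C$ there with probability $w(\omega)/p$. Let $\mathsf D$ be the kernel that deletes a uniformly chosen excursion of class $\mathcal C$.

Insertions leading from $\gamma$ to $\gamma'$ correspond bijectively to deletions leading from $\gamma'$ to $\gamma$. For each of them, $w(\gamma')=w(\gamma)w(\omega)$ and $L_\gamma(y)=s(\gamma')$. Therefore
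$$w(\gamma)\,\mathsf I(\gamma,\gamma')=\rho(\gamma')\,w(\gamma')\,\mathsf D(\gamma',\gamma).$$
Apply the kernels successively to the measure $w|_{\mathcal S}$. By this identity and induction, the measure after $i$ steps is at most $b^iw$ in case (i), and at most $b^{-i}w$ in case (ii). The total mass is preserved, and the final measure is carried by $\mathcal S'$. ∎

## 3. The upper bound

In this section assume that $G(n)\to\infty$. Define
$$\theta(h)=\sqrt{\frac{\log h}h}+\sum_{i:\,h_i<h}\frac1{g_i}\sqrt{\frac{h_i}h}.$$
Since $g_i\to\infty$ and $h_{i+1}\ge 2h_i$, we have $\theta(h)\to0$. Also $\sqrt h\,\theta(h)$ is nondecreasing.

**Proposition 3.1.** *For each $r\ge2$ and all large $H$,*
$$\sum_{h=H}^{2H}P(E_{h,r})\le CH\,\theta(2H)^{r-1}.$$

### 3.1 Chaining

Fix $h$, and let $\Omega$ be the set of paths with $\max L_\gamma\le h$. For $\gamma\in\Omega$ define the *deficit* $\operatorname{def}(\gamma)=h+1-\ell(\gamma)\in\{1,\dots,h\}$. Put
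$$Z(\beta)=\sum_{\gamma\in\Omega}w(\gamma)e^{-\beta\operatorname{def}(\gamma)}\qquad(\beta\ge0).$$
This function is nonincreasing, and $Z(0)=ET_{h+1}$.

**Lemma 3.2.** *Suppose that $g=G(m)\ge4$, that $j$ is an integer with $1\le j\le h/4$, and that $\Delta\ge16j/(gh)$. Then for all $\beta\ge0$,*
$$Z(\beta+2\Delta)\le h^2m+2e^{-\Delta j}Z(\beta).$$

*Proof.* Let $\mathcal C$ be the set of excursions of length at most $m$ at the endpoint. Its weight is $p\ge1-1/g$ by (2.1). Let $\kappa$ be the number of excursions of $\gamma$ at its endpoint that are longer than $m$. Insertions and deletions preserve $\kappa$. When there are $s$ excursions in all, $\rho$ equals
$$\rho_\kappa(s)=(1-\kappa/s)/p,$$
which is nondecreasing in $s$. For $\gamma\in\Omega$ we have $s=h-\operatorname{def}(\gamma)$. We cover $\Omega$ by three sets.

*Paths with $\rho_\kappa(h)\le e^{\beta+2\Delta}$.* To such a path of deficit $k$, apply $k$ insertions. The result has level $h+1$. Its rank is at most $hm$, because every site not touched by the inserted excursions still has local time at most $h$. By Lemma 2.1(i) and (2.5), these paths of deficit $k$ have weight at most $e^{(\beta+2\Delta)k}hm$. Summing over $k$, their contribution to $Z(\beta+2\Delta)$ is at most $h^2m$.

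*Paths of deficit greater than $j$.* These contribute at most $e^{-2\Delta j}Z(\beta)$.

*Paths of deficit at most $j$ with $\rho_\kappa(h)>e^{\beta+2\Delta}$.* Here $\kappa<(1-p)h\le h/g$. For $h-2j\le s\le h$,
$$\frac{\rho_\kappa(s)}{\rho_\kappa(h)}=1-\frac{\kappa(h-s)}{s(h-\kappa)}\ge1-\frac{8j}{gh}\ge e^{-\Delta}.$$
So we can make $j$ deletions, with $\rho\ge e^{\beta+\Delta}$ before each. By Lemma 2.1(ii), these paths of deficit $k$ have weight at most
$$e^{-(\beta+\Delta)j}\,w\{\gamma\in\Omega:\operatorname{def}(\gamma)=k+j\}.$$
Multiplying by $e^{-\beta k}$ and summing over $k$ bounds their contribution by $e^{-\Delta j}Z(\beta)$. ∎

**Lemma 3.3.** *There is a constant $C_1$ such that $Z(C_1\theta(h))\le h^{2\alpha}$ for all large $h$.*

*Proof.* Let $i_0$ be the least $i$ with $m_i\ge h$. Then $m_{i_0}\le h^2$, and $g_{i_0}\ge4$ for large $h$. Let $i_1$ be the least $i\ge i_0$ with $h_i\ge h$. For $i_0\le i<i_1$ put
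$$j_i=\lfloor\sqrt{hh_i}/4\rfloor,\qquad\Delta_i=\frac{16\alpha}{g_i}\sqrt{\frac{h_i}h}.$$
These satisfy the hypotheses of Lemma 3.2 with $m=m_i$. Since $j_i\ge\sqrt{hh_i}/8$, we have $\Delta_ij_i\ge2\alpha2^i$, and so $e^{-\Delta_ij_i}\le m_i^{-2\alpha}=m_{i+1}^{-\alpha}$.

Set $\beta_{i_1}=0$ and $\beta_i=\beta_{i+1}+2\Delta_i$. By (2.3), $Z(\beta_{i_1})\le m_{i_1}^\alpha$. If $Z(\beta_{i+1})\le m_{i+1}^\alpha$, then Lemma 3.2 gives
$$Z(\beta_i)\le h^2m_i+2\le m_i^\alpha.$$
By downward induction, $Z(\beta_{i_0})\le h^{2\alpha}$. Finally $\beta_{i_0}\le32\alpha\,\theta(h)$. ∎

Call $\gamma$ *$h$-bad* if $\ell(\gamma)=\max L_\gamma=h$ and some excursion $\omega$ at its endpoint, with $w(\omega)\ge p_0$, occurs in $\gamma$ at least $w(\omega)h(1+K\theta(h))$ times.

**Lemma 3.4.** *Given $r$, the constant $K$ can be chosen so that the $h$-bad paths have total weight at most $h^{-r}$ for all large $h$.*

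*Proof.* At each site there are at most $1/p_0$ candidates for $\omega$. Number them, and treat each number separately.

Write $\theta=\theta(h)$ and $j=\lceil\sqrt{h\log h}\rceil$, so that $j\le2h\theta$ and $j\theta\ge\log h$. Delete $j$ copies of $\omega$. If $K\ge8/p_0$ and $h$ is large, then before each deletion
$$\rho\ge1+(K-2/p_0)\theta\ge e^{K\theta/2}.$$
The result lies in $\Omega$ and has deficit $j+1$. By Lemmas 2.1(ii) and 3.3, the $h$-bad paths have weight at most
$$p_0^{-1}\,e^{-K\theta j/2}\,e^{C_1\theta(j+1)}\,h^{2\alpha}.$$
This is at most $h^{-r}$ if $K$ is large. ∎

### 3.2 Breaking a tie

*Proof of Proposition 3.1.* Let $J=\lfloor1/\theta(2H)\rfloor$. Then $J^2\le2H$, and $\theta(h)\le\sqrt2/J$ for $H\le h\le2H$. For every set $A$ of $r$ sites, fix an ordering $x_1,\dots,x_r$ and cycles $\omega_1,\dots,\omega_r$ as in (H2).

Let $\mathcal T(A,h)$ be the set of paths that end in $A$, have local time $h$ on $A$ and less than $h$ elsewhere, and have no $h$-bad initial segment. Stopping the chain at $T_{h,r}$ and using Lemma 3.4, we get
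$$P(E_{h,r})\le h^{-r}+\sum_Aw(\mathcal T(A,h)).\tag{3.1}$$

Let $1_{\omega_i}$ be the indicator of the set of sites of $\omega_i$. For $\mathbf j\in\{1,\dots,J\}^r$, let $\mathcal S(A,h,\mathbf j)$ be the set of paths $\gamma$ ending in $A$ for which
$$L_\gamma-\sum_ij_i1_{\omega_i}$$
equals $h$ on $A$ and is less than $h$ elsewhere. Inserting $j_i$ copies of $\omega_i$ at $x_i$, for $i=1,\dots,r$, leads from $\mathcal T(A,h)$ to $\mathcal S(A,h,\mathbf j)$.

A path in $\mathcal T(A,h)$ has fewer than $w(\omega_i)h(1+K\theta(h))$ copies of $\omega_i$ at $x_i$, because its segment up to the last visit to $x_i$ is not $h$-bad. Inserting a cycle anywhere raises this count by at most two. After an insertion at $x_i$ there are at least $h$ excursions at $x_i$. So after each of our at most $rJ$ insertions,
$$\rho\le1+K\theta(h)+\frac{2rJ}{p_0h}\le1+\frac CJ.$$
Lemma 2.1(i) now gives
$$w(\mathcal T(A,h))\le C\,w(\mathcal S(A,h,\mathbf j)).\tag{3.2}$$

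Suppose that $\gamma\in\mathcal S(A,h,\mathbf j)$. Then $h\le\ell(\gamma)\le h+rJ$. The set $\{L_\gamma\ge h\}$ contains $A$ and lies in the union of the cycles $\omega_i$, so it has at most $rk_0$ elements. This has two consequences.

First, $\gamma$ has rank at most $rk_0$. By (2.5), the union of all the sets $\mathcal S(A,h,\mathbf j)$ with $H\le h\le2H$ has weight at most $CH$.

Second, a given $\gamma$ lies in at most $CJ$ of these sets. There are at most $rJ+1$ choices of $h$, and then at most $2^{rk_0}$ choices of $A$. After that, $\mathbf j$ is determined by the triangular system
$$L_\gamma(x_k)-h=j_k+\sum_{i<k}j_i1_{\omega_i}(x_k),\qquad k=1,\dots,r.$$

Summing (3.2) over $A$, $h$ and $\mathbf j$ therefore gives
$$J^r\sum_{h=H}^{2H}\sum_Aw(\mathcal T(A,h))\le CJH.$$
Together with (3.1), this proves the proposition. ∎

**Corollary 3.5.** *If $r\ge4$ and $S_r<\infty$, then $Ef(r)<\infty$.*

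*Proof.* The hypothesis forces $G(n)\to\infty$. Put $q=r-1\ge3$. By Proposition 3.1, it suffices to show that $\sum_HH\theta(H)^q<\infty$, where $H$ runs over the powers of $2$.

The first term of $\theta$ contributes a finite sum, because $q>2$. For the second term, note that $\sum_{i:h_i<H}(h_i/H)^\eta\le C_\eta$ for every $\eta>0$. Hölder's inequality then gives
$$\Big(\sum_{i:h_i<H}g_i^{-1}(h_i/H)^{1/2}\Big)^q\le C\sum_{i:h_i<H}g_i^{-q}(h_i/H)^{2q/5}.$$
Multiply by $H$ and sum over $H$. Since $2q/5>1$, the result is at most
$$C\sum_ih_ig_i^{-q}=C\sum_i2^ig_i^{2-r},$$
which is finite by (2.4). ∎

## 4. The divergent case

**Proposition 4.1.** *For all $h,r,n\ge2$,*
$$P(E_{h,r}\mid\mathcal F_{T_h})\ge(2C_0G(n))^{1-r}-\frac rn\sup_xE_xT_h.$$

*Proof.* Work conditionally on $\mathcal F_{T_h}$, and write $P'$ for the conditional law. Kill the chain after time $\zeta$, where $\zeta-T_h$ is independent of the chain and $P'(\zeta-T_h\ge k)=(1-1/n)^k$. Splitting time into blocks of length $n$ bounds the Green function of the killed chain:
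$$\sum_k(1-1/n)^kP_x(X_k=x)\le2G_x(n)\le\Gamma:=2C_0G(n).$$
Decomposing at the last visit to $x$, we obtain for every set $F\not\ni x$
$$P_x(\text{the killed chain avoids }F)\le\Gamma\,P_x(\text{it avoids $F\cup\{x\}$ at all positive times}).\tag{4.1}$$

Let $x_k=X_{T_{h,k}}$. Let $A_k$ be the event that $T_{h,k}\le\zeta$ and that, for each $i\le k$, the site $x_i$ is not visited during $(T_{h,i},\zeta]$. Let $B_1$ be the sure event and $B_{k+1}=A_k\cap\{T_{h,k+1}\le\zeta\}$.

The strong Markov property at $T_{h,k}$, and (4.1) with $F=\{x_1,\dots,x_{k-1}\}$, give $P'(A_k)\ge P'(B_k)/\Gamma$.

On $A_k\setminus B_{k+1}$, the part of the path from time $T_{h,k}$ to time $\zeta$ visits no site $h$ times. By the strong Markov property again,
$$P'(A_k\setminus B_{k+1})\le\varepsilon:=n^{-1}\sup_xE_xT_h.$$
Thus $P'(B_{k+1})\ge P'(B_k)/\Gamma-\varepsilon$, and so $P'(B_r)\ge\Gamma^{1-r}-r\varepsilon$. Finally $B_r\subset E_{h,r}$. ∎

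**Corollary 4.2.** *If $r\ge3$ and $S_r=\infty$, then almost surely $\#\mathcal K_n\ge r$ i.o.*

*Proof.* Fix an integer $\nu$ with $2^\nu\ge\alpha+3$. For large $i$ and $h_{i-1}<h\le h_i$, apply Proposition 4.1 with $n=m_{i+\nu}$. By (2.3),
$$P(E_{h,r}\mid\mathcal F_{T_h})\ge c\,g_{i+\nu}^{1-r}-r\,m_i^{-3}.\tag{4.2}$$
The number of such $h$ lies between $h_i/4$ and $m_i^2$, so the error terms are summable over $h$. Also $E_{h,r}\in\mathcal F_{T_{h+1}}$. By Lévy's conditional Borel–Cantelli lemma, it suffices to show that $\sum b_i=\infty$, where $b_i=2^ig_ig_{i+\nu}^{1-r}$.

Put $a_i=2^ig_i^{2-r}$. If $g_{i+\nu}\ge2^{\nu+1}g_i$, then $a_{i+\nu}\le a_i/2$. Otherwise $a_{i+\nu}\le2^{2\nu+1}b_i$. In both cases
$$a_{i+\nu}\le a_i/2+Cb_i.$$
If $\sum b_i$ were finite, the partial sums of $\sum a_i$ would therefore be bounded. This contradicts (2.4). ∎

**Remark.** If $G(n)\asymp\log n$, then $h_i\asymp4^i$. Proposition 3.1 and (4.2) give, for large $H$,
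$$cH^{-(r-1)/2}\le\frac1H\sum_{h=H}^{2H}P(E_{h,r})\le CH^{-(r-1)/2}(\log H)^{r-1}.$$
For planar simple random walk, the lower bound in [5] has exponent $1/2$ per additional favourite, while the upper bound there has an exponent slightly above $1/3$. The display shows that $1/2$ is correct on average over levels.

## 5. Three favourites for every recurrent walk

**Proposition 5.1.** *If $X$ is a recurrent random walk on $\mathbb Z^d$ with $\mu\ne\delta_0$, then almost surely $\#\mathcal K_n\ge3$ i.o.*

The excursions of $X$ at $0$ are i.i.d., and permuting finitely many of them changes $L_n$ for only finitely many $n$. By the Hewitt–Savage law, it suffices to prove that the event has positive probability.

By recurrence, $X$ is irreducible on the group $\Lambda$ generated by the support of $\mu$. All sites below lie in $\Lambda$.

### 5.1 Independent dominoes

Recurrence implies that the support of $\mu$ contains two distinct points $a,b$. Put $v=a-b$. Partition $\Lambda$ into *dominoes* $\{y,y+v\}$, by pairing consecutive points in each coset of $\mathbb Zv$.

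Consider occurrences of the two words
$$aaabbb\qquad\text{and}\qquad aababb$$
in the sequence of steps. Every nonempty proper prefix of either word has more $a$'s than $b$'s, and every nonempty proper suffix has fewer. Hence distinct occurrences never overlap. Replacing one word by the other therefore preserves the set of positions of all occurrences. The replacement changes the walk only at the time $t$ of the third letter, where $X_t$ switches between $X_{t-1}+a$ and $X_{t-1}+b$. If these two sites form a domino $D$, we call $t$ a *free time of $D$*.

Let $\mathcal G$ be the $\sigma$-field generated by the set of free times and by the positions at all other times. Write $\mathbf P=P(\cdot\mid\mathcal G)$ and $\mathbf E=E(\cdot\mid\mathcal G)$. The two words have equal probability. So under $\mathbf P$, the positions at free times are independent and uniform on their dominoes.

Let $D_t$ be the domino containing $X_t$, and let $F_t(D)$ be the number of free times of $D$ up to time $t$. Both are $\mathcal G$-measurable. Under $\mathbf P$:

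* the local time processes of different dominoes are independent;
* the sum $\sum_{x\in D}L_t(x)$ is constant;
* for $x\in D$, $L_t(x)$ is a constant plus a $\mathrm{Bin}(F_t(D),1/2)$ variable.

Put $Y_t(D)=\max_{x\in D}L_t(x)$. We claim that
$$\mathbf P(Y_t(D)=h)\ge ch^{-1/2}\,\mathbf P(Y_t(D)<h)\,\mathbf P(Y_t(D)\ge h).\tag{5.1}$$
We may assume that $\mathbf P(Y_t(D)<h)>0$, so that $F=F_t(D)\le2h$. For $S\sim\mathrm{Bin}(F,1/2)$, the ratio $P(S=k)/P(S\ge k)$ increases in $k$, by log-concavity. Comparing with the central value and using symmetry, we get for every integer $k$
$$P(S=k)\ge c(F+1)^{-1/2}\min\{P(S\le k),P(S\ge k)\}.$$
In terms of the binomial variable $S$ of the domino, $\{Y_t(D)<h\}=\{k_1<S<k_2\}$ and $\{Y_t(D)=h\}=\{S\in\{k_1,k_2\}\}$ for some integers $k_1<k_2$. Applying the last bound at $k_1$ and $k_2$ proves (5.1).

**Lemma 5.2.** *There are $c_0,c,C>0$ with the following property. Let $\sigma$ be a finite stopping time, $y$ an $\mathcal F_\sigma$-measurable site, $z\in\{0,2v,4v\}$ and $k\ge1$. Except with probability $Ce^{-ck}$, the domino containing $y+z$ has at least $c_0k$ free times strictly between the first and the $k$-th visits to $y$ in $[\sigma,\infty)$.*

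*Proof.* By irreducibility, some path from $y$ to $y$ contains one of the two words, placed so as to give a free time of this domino. Up to translation, finitely many such paths suffice for all $y$ and $z$. Suppose that each consists of at most $k'$ excursions at $y$. Divide the excursions at $y$ after $\sigma$ into groups of $k'$. The groups begin with the required path independently, each with probability bounded below. The Chernoff bound completes the proof. ∎

Let $M_h$ be the event that, for each $z\in\{0,2v,4v\}$, the domino $D$ containing $X_{T_h}+z$ satisfies $F_{T_h}(D)\ge c_0h$. Take a union bound over the time $\sigma\le n$ of the first visit to $X_{T_h}$. Lemma 5.2 with $y=X_\sigma$ gives
$$P(M_h^c)\le ET_h/n+C(n+1)e^{-ch}.$$
Since $G(m)\to\infty$, (2.2) shows that $ET_h=e^{o(h)}$. Taking $n=\lceil e^{ch/2}\rceil$, we obtain
$$P(M_h)\to1.\tag{5.2}$$

### 5.2 The neighbours of an isolated favourite

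Let $I_h$ be the event that at time $T_h$ every site other than $X_{T_h}$ has local time less than $h-\lfloor\sqrt h/2\rfloor$.

**Lemma 5.3.** *For each nonzero $z\in\Lambda$,*
$$\lim_{K\to\infty}\limsup_{h\to\infty}P\big(I_h,\ L_{T_h}(X_{T_h}+z)<h-K\sqrt h\big)=0.$$

*Proof.* Identify $I_h$ with a set of paths stopped at $T_h$. Write $x$ for the endpoint, $y=x+z$, and $j=\lfloor\sqrt h/2\rfloor$.

Let $\mathcal C$ be a set of excursions at $x$, or a set of excursions at $y$ that each visit $x$ exactly once. Use the notation $p,s,N$ of Lemma 2.1. For $K\ge1$ we claim that
$$P\big(I_h,\ N\ge ps+K\sqrt h\big)\le\Big(1+\frac K{2\sqrt h}\Big)^{-j}.\tag{5.3}$$
To see this, make $j$ deletions. Since $s\le h$, we have $\rho\ge1+K/(2\sqrt h)$ before each. The result has level $h-j$ and rank $1$, so (5.3) follows from Lemma 2.1(ii) and (2.5). The right side of (5.3) tends to $e^{-K/4}$ as $h\to\infty$.

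Fix self-avoiding paths $\omega^-$ from $y$ to $x$ and $\omega^+$ from $x$ to $y$, using translates for different $x$. Let $p^-,p^+\in(0,1)$ be their weights. Let $\mathcal C^+$ be the set of excursions at $x$ that begin with $\omega^+$, and $\mathcal C^-$ the set of those that end with $\omega^-$. The walk and its time reversal are both recurrent, so $\mathcal C^\pm$ has weight $p^\pm$.

Apply (5.3) to the complements of $\mathcal C^\pm$. Outside the two exceptional events, the numbers $N^\pm$ of excursions in $\mathcal C^\pm$ satisfy
$$N^\pm\ge p^\pm(h-1)-K\sqrt h.$$

Let $W$ be the number of excursions in $\mathcal C^-$ that are immediately followed by one in $\mathcal C^+$. Permuting the $h-1$ excursions at $x$ preserves both $I_h$ and the weight. So, given the initial piece and the multiset of excursions, their order is uniform. Under this conditioning, $W$ has mean at least $N^-N^+/(h-1)-1$. Its variance is at most $Ch$, because the indicators for disjoint pairs of positions have covariance $O(1/h)$. By Chebyshev's inequality, for large $h$ and outside a further event of probability at most $C/K^2$,
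$$W\ge p^-p^+h-4K\sqrt h.$$

The concatenation $\omega^-\omega^+$ is an excursion at $y$, of weight $p^-p^+$, that visits $x$ exactly once. It occurs at least $W$ times in the path. Apply (5.3) to this single excursion. Outside one more exceptional event,
$$W\le p^-p^+L_{T_h}(y)+K\sqrt h.$$

Hence $L_{T_h}(y)\ge h-5K\sqrt h/(p^-p^+)$ on $I_h$, except with probability at most $3e^{-K/4}+C/K^2+o(1)$. ∎

### 5.3 Good times

Let $R_{t,h}=\{Y_{t-1}(D_t)<h=Y_t(D_t)\}$. By independence,
$$\mathbf P(T_h=t)=\mathbf P(R_{t,h})\prod_{D\ne D_t}\mathbf P(Y_t(D)<h).\tag{5.4}$$
Call the pair $(t,h)$ *$\varepsilon$-good* if the following two $\mathcal G$-measurable conditions hold.

**(G1)** $\prod_{D\ne D_t}\mathbf P(Y_t(D)<h)\ge\varepsilon$.

**(G2)** There are two disjoint families of dominoes, neither containing $D_t$, over each of which $\sum_D\mathbf P(Y_t(D)\ge h)\ge\varepsilon$.

Conditions of this kind are always computed for deterministic $t$ and then evaluated at a random time. If (G1) fails at $t$, then $\mathbf P(T_h\ge t)<\varepsilon$. This observation and (5.4) give
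$$\mathbf P(\text{(G1) fails at }t=T_h)\le\varepsilon,\qquad\sum_{t:\ \text{(G1) holds}}\mathbf P(R_{t,h})\le1/\varepsilon.\tag{5.5}$$

Let $\phi_\varepsilon(h)$ be the probability that $(T_h,h)$ is $\varepsilon$-good. It can only increase when $\varepsilon$ decreases.

**Lemma 5.4.** *There are $\varepsilon,c>0$ such that $\phi_\varepsilon(h)+\phi_\varepsilon(h+\lfloor\sqrt h\rfloor)\ge c$ for all large $h$.*

*Proof.* Put $\eta=1/64$ and $\pi_t(x)=\mathbf P(L_t(x)\ge h)$. Let $U=\{\pi_{T_h}(X_{T_h})\le\eta\}$.

**Case 1: $P(U)\ge1/2$.** The quantity $\Sigma_t=\sum_x\min(\pi_t(x),\eta)$ is nondecreasing in $t$. It vanishes at $t=0$ and tends to infinity by recurrence. Let $t^*$ be the last $t$ with $\Sigma_t<1/8$.

The function $t\mapsto\pi_t(x)$ is the conditional distribution function of the time of the $h$-th visit to $x$. So the $\mathbf P$-probability that this visit occurs at a time $t\le t^*$ with $\pi_t(x)\le\eta$ is at most $\min(\pi_{t^*}(x),\eta)$. Summing over $x$ gives
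$$P(U,\ \Sigma_{T_h}<1/8)\le1/8.$$

If $\Sigma_t\ge1/8$, then
$$\sum_{D\ne D_t}\min\{\mathbf P(Y_t(D)\ge h),\eta\}\ge1/16-\eta=3\eta.$$
Collect terms until their sum first reaches $\eta$. The remaining terms also sum to at least $\eta$, so (G2) holds with $\varepsilon=\eta$. By (5.5), $\phi_\eta(h)\ge1/2-1/8-\eta>1/4$.

**Case 2: $P(U)<1/2$.** By (5.2), $P(U^c\cap M_h)\ge1/4$ for large $h$. Put $j=\lfloor\sqrt h\rfloor$ and $h'=h+j$. We first show that $P(I_{h'})$ is bounded below.

Consider a pair $(t,x)$ with
$$\mathbf P(T_h=t,X_t=x)>0,\qquad\pi_t(x)>\eta,\qquad F_t(D_t)\ge c_0h.$$
The total local time of $D_t$ at time $t$ is then less than $2h$, so $F_t(D_t)\le2h$. Since $\pi_t(x)>\eta$, Hoeffding's inequality gives $h\le\mathbf EL_t(x)+3\sqrt h$.

Condition also on $X_t=x$, which cannot lower the mean of $L_t(x)$. Then $L_t(x)$ is a constant plus a variable $S\sim\mathrm{Bin}(F,1/2)$ with $F\ge c_0h-1$. The value $h$ corresponds to $S=k$ for some $k\le F/2+3\sqrt h$. Hence
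$$\frac{\mathbf P(X_t=x,\ L_t(x)=h')}{\mathbf P(X_t=x,\ L_t(x)=h)}=\prod_{i=k}^{k+j-1}\frac{F-i}{i+1}\ge\Big(1-\frac C{\sqrt h}\Big)^j\ge c.$$
When $L_t(x)=h'$, the other site of $D_t$ has local time less than $h$. Multiplying by the probability that $Y_t(D)<h$ for all $D\neq D_t$, we obtain
$$\mathbf P(I_{h'},\ T_{h'}=t,\ X_t=x)\ge c\,\mathbf P(T_h=t,\ X_t=x).$$
Sum over these pairs $(t,x)$ and take expectations. This gives $P(I_{h'})\ge c\,P(U^c\cap M_h)\ge c_1$ for a constant $c_1>0$.

By Lemma 5.3 and (5.2), there is a constant $K$ such that, for large $h$, the following event has probability at least $c_1/2$:
$$M_{h'}\cap\{L_{T_{h'}}(X_{T_{h'}}+z)\ge h'-K\sqrt{h'}\ \text{ for }z=2v,4v\}.\tag{5.6}$$

Put $\delta=c_1/12$. Remove from (5.6) the part on which (G1), with $\varepsilon=\delta$, fails at $(T_{h'},h')$. By (5.5), this part has probability at most $\delta$.

Next, for $z=2v$ and $z=4v$, remove the remaining part on which $(t,x)=(T_{h'},X_{T_{h'}})$ satisfies
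$$\mathbf P\big(L_t(x+z)\ge h'-K\sqrt{h'}\big)<\delta^2.$$
The sites $x$ and $x+z$ lie in different dominoes. So each such pair $(t,x)$ contributes at most $\delta^2\,\mathbf P(R_{t,h'},X_t=x)$. By (5.5), each of these two parts has probability at most $\delta$.

What is left has probability at least $c_1/4$. For its pairs $(t,x)$ and for $z=2v,4v$, the variable $L_t(x+z)$ is, under $\mathbf P$, a shifted binomial with at least $c_0h'$ trials. It is at least $h'-K\sqrt{h'}$ with probability at least $\delta^2$, and $K\sqrt{h'}$ is a bounded number of standard deviations. By the central limit theorem, $\mathbf P(L_t(x+z)\ge h')\ge\varepsilon$ for large $h$, where $\varepsilon\in(0,\delta]$ is a constant.

The sites $x$, $x+2v$, $x+4v$ lie in three distinct dominoes, so (G2) holds with two one-element families. Thus $\phi_\varepsilon(h')\ge c_1/4$. ∎

### 5.4 The second moment

Fix $\varepsilon$ as in Lemma 5.4, and write "good" for "$\varepsilon$-good". For each good $(t,h)$, choose families $\mathcal A_{t,h},\mathcal B_{t,h}$ as in (G2), in a $\mathcal G$-measurable way. Put
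$$\lambda_{t,h}=\sum_{D\in\mathcal A_{t,h}}\mathbf P(Y_t(D)=h),\qquad\lambda'_{t,h}=\sum_{D\in\mathcal B_{t,h}}\mathbf P(Y_t(D)=h),\qquad u_{t,h}=\frac1{h\,\lambda_{t,h}\lambda'_{t,h}}.$$
By (5.1), (G1) and (G2),
$$\lambda_{t,h},\ \lambda'_{t,h}\ge ch^{-1/2},\qquad u_{t,h}\le C.\tag{5.7}$$

For $A\in\mathcal A_{t,h}$ and $B\in\mathcal B_{t,h}$, let
$$Q_{t,h}(A,B)=R_{t,h}\cap\{Y_t(A)=Y_t(B)=h\}.$$
Let $Q^*_{t,h}(A,B)$ be the event that, in addition, $Y_t(D)<h$ for all $D\notin\{D_t,A,B\}$. Define
$$V_h=\sum_{t:\,(t,h)\text{ good}}\ \sum_{A,B}u_{t,h}\,1_{Q^*_{t,h}(A,B)}.$$

Let $\sigma_h$ be the stopping time at which a third domino reaches $Y=h$. A nonzero term of $V_h$ must have $t=\sigma_h$, and then $A$ and $B$ are determined. So at most one term is nonzero, and $V_h\le C$. Moreover, $V_h>0$ implies $E_{h,3}$.

By independence and (5.4), each good $t$ contributes at least $\mathbf P(T_h=t)/h$ to $\mathbf EV_h$. By independence and (5.5),
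$$\sum_{t\text{ good}}\sum_{A,B}u_{t,h}\,\mathbf P(Q_{t,h}(A,B))=\frac1h\sum_{t\text{ good}}\mathbf P(R_{t,h})\le\frac1{\varepsilon h}.\tag{5.8}$$
Hence
$$\phi_\varepsilon(h)/h\le EV_h\le C/h.\tag{5.9}$$

**Lemma 5.5.** *For $l<h$ and $k=h-l$,*
$$E[V_lV_h]\le\frac C{lk}+Ce^{-ck}.$$

*Proof.* Apply Lemma 5.2 at time $\sigma_l$, with $z=0$, to the six sites of the first three dominoes that reach $Y=l$. Let $O$ be the event that its conclusion holds for all six. Then $E[V_lV_h;O^c]\le Ce^{-ck}$.

Fix a term $(s,A,B)$ of $V_l$, and put $\mathcal D=\{D_s,A,B\}$. For $t>s$, call a domino $D$ *admissible* if either $D\notin\mathcal D$ or $F_t(D)-F_s(D)\ge c_0k$.

Suppose that $O$, $Q^*_{s,l}(A,B)$ and $Q^*_{t,h}(A',B')$ all occur. Then $s=\sigma_l<t$. Each of $A'$ and $B'$ contains a site visited at least $k$ times during $(s,t]$. So both are admissible.

Let $\mathbf P'$ be $\mathbf P$ conditioned further on the positions at the free times, up to $s$, of the dominoes in $\mathcal D$. This information determines whether $Q_{s,l}(A,B)$ occurs. Under $\mathbf P'$ the dominoes are still independent, and those outside $\mathcal D$ keep their laws.

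An admissible $D\in\mathcal D$ has at least $c_0k$ unrevealed free times up to $t$, so $\mathbf P'(Y_t(D)=h)\le C/\sqrt k$. By (5.7),
$$\sum_{\text{admissible }A'\in\mathcal A_{t,h}}\mathbf P'(Y_t(A')=h)\le\lambda_{t,h}+\frac C{\sqrt k}\le C\lambda_{t,h}\sqrt{h/k}.$$
The same bound holds for $\mathcal B_{t,h}$, with $\lambda'_{t,h}$ in place of $\lambda_{t,h}$. Therefore
$$\sum_{t>s\text{ good}}\ \sum_{\text{admissible }A',B'}u_{t,h}\,\mathbf P'(Q_{t,h}(A',B'))\le\frac Ck\sum_{t\text{ good}}\mathbf P'(R_{t,h})\le\frac Ck\Big(\frac1\varepsilon+3\Big).$$
In the last step, the times with $D_t\notin\mathcal D$ contribute at most $1/\varepsilon$, by (5.5). Each domino in $\mathcal D$ contributes at most $1$, since it reaches $Y=h$ only once.

Multiply by $u_{s,l}1_{Q_{s,l}(A,B)}$, apply $\mathbf E$, and sum over $(s,A,B)$ using (5.8). This gives $E[V_lV_h;O]\le C/(lk)$. ∎

*Proof of Proposition 5.1.* Let $V=\sum_{h=H}^{H^2}V_h$. The map $h\mapsto h+\lfloor\sqrt h\rfloor$ is injective and at most doubles $h$. So (5.9) and Lemma 5.4 give $EV\ge c\log H$ for large $H$.

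To bound $EV^2$, fix a large constant $C'$. For $0\le h-l\le C'\log H$, use $E[V_lV_h]\le C\,EV_l\le C/l$. For $h-l>C'\log H$, use Lemma 5.5, whose exponential term is then at most $CH^{-4}$. We obtain
$$EV^2\le C+\sum_{l=H}^{H^2}\frac Cl\Big(\log H+\sum_{k=1}^{H^2}\frac1k\Big)\le C\log^2H.$$
Thus $P(V>0)\ge(EV)^2/EV^2\ge c$. It follows that $P(\bigcup_{h\ge H}E_{h,3})\ge c$ for all large $H$. So $E_{h,3}$ occurs i.o. with probability at least $c$, and by the zero–one law with probability one. ∎

## 6. Proofs of the main results

**Theorems 1 and 2.** If a random walk cannot return to the origin, then $G\equiv1$ and $\#\mathcal K_n=n+1$, so Theorem 1 is trivial. In all other cases (H1) and (H2) hold. Corollaries 3.5 and 4.2 then give Theorem 1(b) and Theorem 2.

For a transient walk $G$ is bounded, so Theorem 1(a) follows from Corollary 4.2. For a recurrent walk it is Proposition 5.1. ∎

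**Corollary 3.** In case 1, put $e_n=E[|\xi_1|;|\xi_1|>\sqrt n]$. Truncating the steps at $\sqrt n$ and centring gives
$$\max_{k\le n}E|X_k|\le R:=2ne_n+Cn^{3/4}.$$
By Markov's inequality, the expected time spent in $[-2R,2R]$ up to time $n$ is at least $n/2$. Each site receives at most $G(n)$ visits in expectation. Hence $1/G(n)\le C(e_n+n^{-1/4})$. Also
$$\sum_n\frac{e_n^2}n\le C\,E\Big[|\xi_1||\xi_2|\log\big(2+\min(|\xi_1|,|\xi_2|)\big)\Big]\le C\Big(E\big[|\xi_1|\sqrt{\log(2+|\xi_1|)}\big]\Big)^2<\infty.$$
So $S_4<\infty$, and Theorem 1 applies.

In case 2, a walk supported on a line is covered by case 1. Otherwise the local limit theorem gives $G(n)\asymp\log n$, so $S_4<\infty$.

In case 3, the graph is quasi-transitive with quadratic volume growth. The standard return estimates give $P_x(X_k=x)\le C/k$ and $P_x(X_{2k}=x)\ge c/k$, uniformly in $x$; see [8, §§13–14]. Thus $G_x(n)\asymp\log n$ uniformly in $x$. So $S_3=\infty$ and $S_4<\infty$, and Theorem 2 applies.

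For the last family, let $\hat\mu$ be the characteristic function of $\mu$. Splitting the sum at $|x|=1/|t|$ gives
$$1-\hat\mu(t)=\sum_x\mu(x)(1-\cos tx)\asymp|t|\log^{1-\tau}(1/|t|)\qquad(0<|t|\le1/2).$$
On the rest of $[-\pi,\pi]$, the function $1-\hat\mu$ is bounded away from zero. Therefore
$$G(n)\asymp\sum_k(1-1/n)^kP(X_k=0)=\frac1{2\pi}\int_{-\pi}^\pi\frac{dt}{1-(1-1/n)\hat\mu(t)}\asymp1+\int_{1/n}^{1/2}\frac{dt}{t\log^{1-\tau}(1/t)}.$$
So $G(n)\asymp(\log n)^\tau$ for $\tau>0$, and $G(n)\asymp\log\log n$ for $\tau=0$. The walk is recurrent, and $S_r=\infty$ exactly when $\tau(r-2)\le1$. Theorem 1 gives the stated value. ∎
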